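# A quantum McShane–Mirzakhani identity and the von Neumann dimension of quantum Teichmüller space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a McShane–Mirzakhani identity for the length operators of quantum Teichmüller theory. We deduce that the Chekhov–Fock–Kashaev representation of the mapping class group is square-integrable, and so has no irreducible subrepresentation. Its von Neumann dimension is the quantum volume of the Virasoro minimal string. The results hold in every genus, for all b>0 and all boundary lengths, when there are at least two punctures. With one puncture, square-integrability and the dimension formula hold for almost every boundary length.

## 1. Introduction

Let S be an oriented surface of genus g with n≥1 punctures, where χ=2g−2+n>0. Let Γ be its pure mapping class group. Fix ħ=b²>0 and boundary lengths L=(L₁,…,Lₙ). Quantum Teichmüller theory gives a projective unitary representation π of Γ on a Hilbert space H_S(L). We ask how π decomposes, and how many states remain after dividing by Γ.

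### Previous results

The representation was constructed by Kashaev [K1] and Chekhov–Fock [CF]; see also [FG, Kim]. Kashaev [K2] diagonalized Dehn twists. Teschner [T] showed that π factorizes when S is cut along a curve, and Schrader–Shapiro [SS] proved an algebraic version in higher rank. These results describe π on stabilizers of curves. I know of no earlier result that decides whether π is irreducible. The conjecturally equivalent representation on Virasoro conformal blocks was recently constructed in [BGKRX].

Building on Maloney [Ma] and Eberhardt [E], Collier–Eberhardt–Mühlmann–Rodriguez [CEMR] proposed that the states modulo Γ are counted by the *quantum volume*

$$V_{g,n}=\int_{\overline{\mathcal M}_{g,n}}\exp\Big(\frac{b^2+b^{-2}}4\kappa_1+\sum_iP_i^2\psi_i-\sum_{k\ge1}\frac{B_{2k}\,\kappa_{2k}}{2k\,(2k)!}\Big),\qquad L_i=4\pi bP_i .$$

Their argument is an index computation on compactified moduli space. It makes no statement about π, and V_{g,n} is usually not an integer. We prove the proposal as a theorem about π.

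### New results

Let ξ, ξ′ be independent random variables with distribution function 1/(1+e^{−x}). Put

$$\varphi(x)=\mathbb E\,(x+\xi+\hbar\xi')_+,\qquad F_L(x)=\int_0^1\varphi'(x-sL)\,ds,\qquad K(L,x)=F_L\Big(\frac{L-x}2\Big).$$

The function φ is the quantum logarithm of [CF]. At ħ=0 it is log(1+eˣ). A *curve* means an essential, nonperipheral simple closed curve, and ℓ_α denotes the length operator of a curve α (see §4).

**Theorem A.** Let n≥2, χ≥2 and all Lᵢ≥0. Then, with strong convergence,

$$\sum_{(\alpha,\alpha')}K(L_1,\ell_\alpha+\ell_{\alpha'})+\sum_{j=2}^n\sum_{\alpha}\big[K(L_1,\ell_\alpha+L_j)+K(L_1,\ell_\alpha-L_j)\big]=1 .$$

The first sum is over ordered pairs of curves that bound a pair of pants with puncture 1. The inner sum in the second term is over curves that bound a pair of pants with punctures 1 and j.

At ħ=0 this is the identity of McShane [Mc] and Mirzakhani [Mi]. For ħ>0 the summands do not commute.

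Write γ·X=π(γ)Xπ(γ)\*. Call π *square-integrable* if some X≥0 satisfies Σ_{γ∈Γ} γ·X=1. In that case ψ↦(X^{1/2}π(γ)\*ψ)_γ embeds π in a multiple of the twisted regular representation. The *von Neumann dimension* is then dim_Γ H=Tr X.

**Theorem B.** For n≥2 and all Lᵢ≥0, the representation π is square-integrable and

$$\dim_\Gamma H_S(L)=V_{g,n}(L).$$

For n=1 the same holds for almost every L≥0.

For example, the four-punctured sphere has dimension (b²+b⁻²)/4+ΣPᵢ². The theorem is an analogue of the Atiyah–Schmid formula [AS] for a discrete series restricted to a lattice.

**Corollary.** In these cases, if (g,n)≠(0,3), the matrix coefficients of π vanish at infinity and π has no irreducible subrepresentation.

*Proof.* The first property is inherited from the twisted regular representation. That representation generates a finite von Neumann algebra, so an irreducible subrepresentation would be finite-dimensional. Since Γ is infinite, this contradicts the first property. ∎

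I do not treat closed surfaces. For n=1, I neither prove the identity nor remove the null set.

### Method

The starting point is the mechanism of Ip's harmonic analysis on the quantum plane [Ip, §§4.2, 8.3]. A sum of q-commuting positive operators is conjugate to either summand by a quantum dilogarithm, and the Casimir operator can be diagonalized explicitly. In logarithmic form, the first fact says that log(u+v)−log u=φ(log v−log u) is a *positive* operator.

We assemble these increments into an operator-valued measure on a horocycle; compare the classical use of cluster coordinates in [HS]. The Casimir transform computes the masses of McShane's gaps. Classically, the Birman–Series theorem shows that the gaps have full mass. We replace it by a mass-transport argument with traces.

## 2. Shear systems

The function φ is smooth, positive, increasing and convex, and its derivatives are bounded. It satisfies

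φ(x)−φ(−x)=x and 0≤φ(x)−x₊≤φ(0).

Both φ and φ′ decay exponentially at −∞. The function φ″ is even, Schwartz and decreasing on ℝ₊. Its Fourier transform π²ħp²/(sinh πp · sinh πħp) has no real zeros.

Faddeev's quantum dilogarithm is Φ(x)=exp((i/2πħ)∫_{−∞}^x φ). Cauchy–Schwarz gives |Φ−1|²≤Cφ.

Let T be an ideal triangulation; self-folded triangles are allowed. List the sides of each triangle counterclockwise, and let r(f,e) count the occurrences of e directly after f. A *shear system* assigns self-adjoint operators x_e=x_e^T to the edges of every T, subject to two conditions.

- The relations [x_f,x_e]=2πiħ(r(f,e)−r(e,f)) hold in Weyl form.
- A flip of e to e′ acts by

$$x'_{e'}=-x_e,\qquad x'_f=x_f+r(f,e)\varphi(x_e)-r(e,f)\varphi(-x_e).\tag{1}$$

Precisely, x′_f is the conjugate of x_f+r(e,f)x_e by Φ(x_e). Equivalently, it is the conjugate of x_f+r(f,e)x_e by Φ(−x_e)\*.

We use the basic theorem of the subject [K1, CF, T, FG, Kim]. Any Weyl system for one triangulation extends uniquely to a shear system. The sum of the x_e over the edge-ends at a puncture is central and independent of T. For each value L∈ℝⁿ of these *Casimirs* there is a unique irreducible system H_S(L). The representation π is defined by γ·x_e^T=x_{γe}^{γT}. For disconnected surfaces we take tensor products.

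The Schwartz space 𝒮 of the Weyl system does not depend on T, and (1) holds on it. Triangulations containing given arcs are connected by flips fixing those arcs [H]. Hence x_e depends only on the quadrilateral around e.

We write ⟨A⟩_ψ=⟨ψ,Aψ⟩. Limits of unbounded operators are strong resolvent limits.

## 3. Triangles on a loop

Put a curve α in minimal position with T, and set x_α=Σ_e i(α,e)x_e. In the quadrilateral of e, each strand of α cuts off a corner or joins opposite sides. Let v(e) be the number of strands joining the two sides that precede e, minus the number joining the two sides that follow e. Only one of these two kinds can occur.

Then [x_α,x_e]=4πiħv(e). The numbers v(e) transform by (1) with φ(x) replaced by x₊. By (1), flipping e changes x_α by

$$2v(e)\varphi(-x_e)\ \text{ if }v(e)\ge0,\qquad 2v(e)\varphi(x_e)\ \text{ if }v(e)\le0.\tag{2}$$

Suppose α is obtained by pushing a loop c∈T to one side. Let t=(c,e₁,e₂) be the triangle on that side. Then v(e₁)=−1, v(e₂)=1, and v vanishes on all other edges. So

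y_t := x_α/2

depends only on c and t. Flipping e₂ increases it by φ(−x_{e₂}).

Order the triangles on this side of c by the position of their apex in the universal cover, counterclockwise as seen from c. Flipping e₂ increases t.

**Lemma 1.** If c is separating and t<t′, then y_t≤y_{t′} as forms on 𝒮.

*Proof.* Cut along c. A *path* is a simple oriented path from an interior point of c to a marked point or back to c. Ends may slide along c. Paths are ordered by the endpoints of their lifts from a fixed lift of c.

Paths to marked points are the *cores* of the triangles on c. Two distinct disjoint cores span an embedded quadrilateral, so their triangles differ by one flip of e₂. It therefore suffices to find an increasing chain of cores with consecutive terms disjoint.

First we find such a chain of paths. Suppose κ<κ′ intersect, in minimal position. Follow κ to its first crossing with κ′, and turn along κ′ towards the side where the chosen lift of κ′ lies. Lifts of κ′ are disjoint, so the new path lies between κ and κ′. It is simple, misses κ′, and meets κ fewer times than κ′ does. Induction gives the chain.

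A path κ returning to c determines a core κ̂: slide its terminal point, away from its initial point, to the end of c. For a core put κ̂=κ. It remains to join κ̂ to κ̂′ when κ<κ′ are disjoint.

Add disjoint paths until no returning path has its two ends adjacent on c. This is possible because the region bordering the segment between two such ends is not an unmarked disc. It therefore contains a path from that segment to a marked point or to another segment, or else two returning paths with interlaced ends.

Now consider two consecutive ends on c, between the initial points of κ and κ′. They are the initial points of two different paths. The two slides can be made simultaneously, and neither passes either initial point. So the two cores are disjoint and weakly increasing. ∎

## 4. Cutting along a curve

We need a form of Teschner's factorization theorem [T] that tracks shear coordinates, so we prove it. Let τ be the Dehn twist about α, in the direction that increases the triangles on a parallel loop.

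Call α *good* if it is nonseparating or has a puncture on each side. Then some T contains an annulus with core α, made of triangles (c,e₁,e₂) and (c′,e₁,e₂). We can write H_S(L)=L²(ℝ)⊗H₀, where x_{e₁}, x_{e₂} and τ act on the first factor and x_α=4πbx.

We use the following theorem ([K2]; see also [Ip, §8.3] and [FT]). Let S_b be the double sine function. The kernel

$$\Psi_\lambda(x)=S_b(-ix+i\lambda+0)\,S_b(-ix-i\lambda+0)$$

defines a unitary U from L²(ℝ₊, |S_b(b+b⁻¹+2iλ)|²dλ) onto L²(ℝ). It diagonalizes the Casimir operator

$$2\cosh(\ell_\alpha/2):=2\cosh(x_\alpha/2)+e^{(x_{e_1}-x_{e_2})/2},\qquad \ell_\alpha=4\pi b\lambda .$$

It also diagonalizes π(τ), with eigenvalue a constant times e^{±2πiλ²}.

**Lemma 2.** In this situation:

1. U maps C_c^∞(ℝ₊;𝒮(H₀)) into 𝒮.
2. x_α 1_{[0,R]}(ℓ_α) is bounded for each R.
3. τʲ·x_α→±ℓ_α as j→±∞. For ψ as in (1), ⟨τʲ·x_α⟩_ψ=±⟨ℓ_α⟩_ψ+O(|j|^{−∞}).

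*Proof.* The kernel is smooth except for the simple poles (x−λ+i0)⁻¹ and (x+λ+i0)⁻¹. For bounded λ, it decays exponentially with all derivatives as |x|→∞. This gives (1) and (2).

Apply U to e^{2πijλ²}f(λ). By nonstationary phase, the smooth part contributes O(|j|^{−∞}). Convolution with (x+i0)⁻¹ is a multiple of the projection onto frequencies of one sign. So for each sign of j exactly one pole survives.

Up to O(|j|^{−∞}) in 𝒮, the result is e^{2πijx²}c(x)f(|x|), supported on one half-line. Here c does not depend on f, and unitarity identifies |c|² with the spectral density. The two signs of j give opposite half-lines. Since τʲ·x_α increases with j, the signs are as stated. ∎

Now let α be any curve. It cuts the edges of T into pieces. The classes E of parallel pieces are the edges of a triangulation T|α of S∖α, which has two new punctures. Put X_E=Σx_e, with one term for each piece in E. At each new puncture, the X_E add up to x_α.

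**Theorem 3.** There is a self-adjoint operator ℓ_α≥0 with the following property. For each sign, H_S(L) carries a shear system of S∖α such that, for every T,

$$x_E^{T|\alpha}=\lim_{j\to\pm\infty}\tau^j\cdot X_E .$$

This system is ∫₀^∞ H_{S∖α}(L,±ℓ,±ℓ)dℓ, and ℓ_α is multiplication by ℓ. Moreover π(τ)=const·exp(−iℓ_α²/8πħ).

*Proof.* We treat j→+∞. The other direction is the mirror image.

*Step 1: a special triangulation.* If α is good, take T as above and N=1.

Otherwise α bounds an unpunctured subsurface of genus h. Take T containing a loop c parallel to α, with triangle t as in §3. On the unpunctured side, T|α is obtained by collapsing t to an edge, with X_E=x_{e₁}+x_{e₂}. On the other side, c encloses a self-folded triangle whose inner edge has X_E=x_α. Flipping e₂ preserves T|α and moves t to the next edge-side around the new puncture. After N=12h−6 such flips we reach τT.

In both cases let T₀=T, T₁, … be obtained by repeatedly flipping e₂, and put z_k=−x_{e₂}^{T_k}. The X_E satisfy the commutation relations of T|α, and they span the linear forms commuting with x_α. By the Stone–von Neumann theorem they form the system ∫_ℝ H_{S∖α}(L,s,s)ds, with s=x_α.

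*Step 2: decay.* We claim that τʲ·x_α→±ℓ as j→±∞ for an injective ℓ≥0, and that

$$\langle\varphi(z_k)\rangle_\psi=O(k^{-\infty})\quad\text{for a dense set of }\psi.\tag{3}$$

For good α this follows from (2) and Lemma 2. Steps 3 and 4 then finish that case, so we may assume the theorem for good curves.

If α is not good, choose a nonseparating curve δ in the unpunctured side, and choose t disjoint from δ. Each τʲ·x_α is then invariant under the twist about δ. It therefore equals the corresponding operator in the system cut along δ. There α is good, which gives ℓ.

Let t\* be a triangle on c in S∖δ that belongs to a two-triangle annulus around α. Then τ^{−i}t\*<t<τ^{i}t\* for some i. Take ψ whose δ-transform is smooth and compactly supported in ℓ_δ, with values as in Lemma 2(1) for α. Such vectors are dense and lie in 𝒮. Lemmas 1 and 2 give ⟨τʲ·x_α⟩_ψ=⟨ℓ⟩_ψ+O(j^{−∞}). Now (2) gives (3).

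*Step 3: the wave operator.* Use the second form of each flip. The linear substitutions fix every X_E. Each adds to x_{e₂} the X_E of the next edge-side, so N of them add x_α. Their composite is therefore x_e↦x_e+v(e)x_α. This is conjugation by U₀=exp(−ix_α²/8πħ).

Let w_k be the linear form obtained in place of z_k. Then w_{k+N}=w_k−x_α. Put V_k=Φ(w₀)\*⋯Φ(w_{k−1})\*. We have

z_k=V_k w_k V_k\*, and π(τ)ʲ=V_{jN}U₀ʲ up to a phase.

We apply Cook's method. First,

‖(V_{k+1}\*−V_k\*)ψ‖=‖(Φ(z_k)−1)ψ‖,

which is summable by (3). So V_k\* converges strongly to an isometry W. By Step 2, e^{isx_α}W=We^{isℓ}, so the range of W lies in the subspace {x_α>0}.

Next let ψ∈𝒮 have compact x_α-spectrum in (0,∞). By nonstationary phase, the distribution of w_k in ψ gives mass O(k^{−∞}) to (−εk,∞), for some ε>0. Hence Σ‖(Φ(w_k)−1)ψ‖<∞ and V_kψ converges. So W maps onto {x_α>0}.

It follows that π(τ)=W\*U₀W up to a phase, and that

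$$\tau^j\cdot X_E\to W^*X_EW,\qquad j^{-1}\,\tau^j\cdot x_e\to v(e)\ell .\tag{4}$$

Extend the operators W\*X_EW to a shear system of S∖α.

*Step 4: all triangulations.* We show that both limits in (4) persist under a flip of e. For the second, use

$$e^{isx'_f}=e^{is(x_f+r(e,f)x_e)}\exp\Big(i\epsilon\int_0^s\varphi(x_e+au)\,du\Big),$$

where ε=r(f,e)−r(e,f) and a is a constant. Replace s by s/j. In the limit, φ is replaced by x₊, which is the transformation rule for v. Since ℓ is injective, τʲ·x_e→±∞ whenever ±v(e)>0.

For the first limit, group the terms of (1) by the regions into which α cuts the quadrilateral. A corner region contributes nothing to the change of its X_E, because φ(x)−φ(−x)=x.

- Suppose v(e)=0. The remaining region is a quadrilateral of T|α. That triangulation is flipped, and the X_E change by (1). This passes to the limit.
- Suppose v(e)>0. Then T|α is unchanged. Each strip joining opposite sides contributes 2φ(−x_e). Each of the two three-sided regions contributes φ(−x_e), φ(−x_e) and −φ(−x_e) to its three classes. So the X_E are conjugated by Φ(−x_e)\*, whose τʲ-translates tend strongly to 1.
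- The case v(e)<0 is symmetric. ∎

Since ℓ_α=lim τʲ·x_α for any T, the length operators are Γ-equivariant. We record four further consequences.

**(a)** The coordinate of a quadrilateral disjoint from α is unchanged by cutting, because it is τ-invariant.

**(b)** A mapping class fixing α and its sides commutes with τ. By irreducibility it acts on each fibre by the representation of S∖α, up to a scalar.

**(c)** Let k be a loop parallel to α, and suppose the triangle on its other side misses α. By (1) and (2), u=x_k+x_α/2 is unchanged by flips fixing that triangle. Hence τʲ·x_k→u∓ℓ_α/2.

**(d)** Let α′≠α be a curve disjoint from α that can be joined in S∖α to a puncture of S. Then ℓ_{α′} equals the length operator of α′ in either cut system.

To prove (d), choose a loop parallel to α′ and a triangle on it, both missing α. They exist because we can triangulate that component of S∖α with its new punctures inside self-folded triangles. Then x_{α′} and all its translates under the twist about α′ are τ-invariant, so cutting does not change them.

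## 5. An operator-valued measure on the horocycle

From now on n≥2 and χ≥2, unless stated otherwise. Let β be puncture 1. Fix a complete finite-area hyperbolic metric, and let O be the circle of geodesic rays leaving β. Let 𝒜⊂O be the set of simple arcs from β to other punctures. Intervals (a,a′) run counterclockwise.

Two distinct disjoint arcs a,a′∈𝒜 are the two inner edges of a digon punctured at β. Their coordinates in this digon satisfy x_a+x_{a′}=L₁.

**Proposition 4.** There are operators m(a,a′)≥0, for a≠a′ in 𝒜, which are additive under concatenation of intervals, have total mass 1, and satisfy

$$m(a,a')=F_{L_1}(x_{a'})\quad\text{when }a,a'\text{ are disjoint}.\tag{5}$$

Any two arcs of 𝒜 are joined by a chain of successively disjoint ones, by the usual surgery [H]. So m is unique and Γ-equivariant.

*Proof.* Replace β by a twice-punctured disc bounded by a curve α. Let c be the loop at one of the two new punctures around the other, so that c is parallel to α. By Theorem 3 the new Hilbert space is ∫₀^∞ H_S(ℓ,L₂,…,Lₙ)dℓ.

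Consider the triangles on c with apex at one of the punctures 2,…,n. They are the lifts of 𝒜 to the universal cover of O, in the same order, and τ is the deck translation. Choose lifts t<t′<τt of a and a′. On Schwartz vectors with bounded ℓ-spectrum, define

$$M(a,a')=\sum_{j\in\mathbb Z}\tau^j\cdot(y_{t'}-y_t).$$

Each term is nonnegative by Lemma 1, and M is additive.

Suppose a and a′ are disjoint. Let d be the side of their digon facing the sector (a,a′), and let d′ be the other side. Let k be the loop around β based at the end of a, so that (d,d′,k) is a triangle. Keep the triangulation outside the digon fixed.

The flip from t to t′ takes place in a quadrilateral with opposite sides c and d. By (1) and (2), it lowers x_d by y_{t′}−y_t. It also moves the apex of the triangle on d from one end of c to the other. Each of these two triangles on d arises from (d,d′,k) by flipping k, in two triangulations that differ by τ. Flipping k lowers x_d by φ(−x_k). Hence, in a suitable triangulation containing k,

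$$y_{t'}-y_t=\tau\cdot\varphi(-x_k)-\varphi(-x_k).$$

So the sum telescopes. By Lemma 2(2), the norms ‖(τʲ·x_k)ψ‖ are bounded, so expectations converge. By (c),

$$M(a,a')=\varphi(\ell/2-u)-\varphi(-\ell/2-u).$$

In the cut system, k has coordinate u−ℓ/2, and flipping k gives a′. Thus M(a,a′)=ℓF_ℓ(x_{a′}). Since F_ℓ(x)+F_ℓ(ℓ−x)=1, the total mass is ℓ.

For general a and a′, additivity expresses M(a,a′)/ℓ as an integer combination of 1 and operators of the form (5). This proves the proposition for almost every L₁>0.

Finally, realize all the spaces H_S(L) on one Hilbert space, with the coordinates of one triangulation affine in L₁. The operators (5) are then strongly continuous in L₁. So positivity and additivity extend to every L₁≥0. ∎

We recall McShane's description of O [Mc; Mi, §4]. Take a pair of pants with boundary (β,α,α′).

- If α and α′ are curves, the pants has two *gaps*, one for each ordering. They are the closed intervals that separate the two rays spiralling to α from the two spiralling to α′. They contain no element of 𝒜.
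- If α′ is puncture j, the pants has one gap. It is bounded by the two rays spiralling to α. It contains exactly one element of 𝒜, the arc to puncture j.

The gaps are pairwise disjoint. A ray outside all gaps is simple, does not end in a cusp, and does not spiral onto a closed geodesic.

For a gap G, let m(G) be the decreasing strong limit of m(a,a′) over intervals (a,a′)⊃G.

**Proposition 5.** The operators m(G) are the summands of Theorem A, and Σ_G m(G)≤1.

*Proof.* Suppose α and α′ are curves. After exchanging them if necessary, choose disjoint a,a′∈𝒜 whose initial pieces run inside the pants to α and α′, with a′ missing α. Twisting in the two directions about α moves a to the two rays spiralling to α. The same holds for α′ and a′.

Apply Theorem 3 first to α and then to α′, using (d). The coordinate x_{a′} tends to a coordinate of the thrice-punctured sphere with Casimirs L₁, ±ℓ_α, ±ℓ_{α′}. So the four limits of m(a,a′) are

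$$F_{L_1}\big((L_1\pm\ell_\alpha\pm\ell_{\alpha'})/2\big).$$

The gap is the smallest of the four limiting intervals. Its mass is therefore the least of these operators, which is K(L₁,ℓ_α+ℓ_{α′}). The other gap is obtained from m(a′,a).

If α′ is puncture j, let a′ be the arc to it. The same argument shows that the two parts into which a′ divides the gap have masses K(L₁,ℓ_α+L_j) and K(L₁,ℓ_α−L_j).

We have seen that each endpoint of a gap is a limit of arcs from outside the gap. So finitely many gaps have disjoint neighbourhoods of the form (a,a′). This gives the inequality. ∎

## 6. Traces and square-integrability

Suppose Σ_{γ∈Γ} γ·X=1. For Γ-invariant A≥0, put Tr_Γ A=Tr(X^{1/2}AX^{1/2}). Inserting a second partition of unity shows that this does not depend on X. Every subgroup Λ is square-integrable too, as one sees by summing X over coset representatives. For Λ-invariant B≥0 with bounded orbit sum,

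$$\operatorname{Tr}_\Gamma\sum_{\gamma\in\Gamma/\Lambda}\gamma\cdot B=\operatorname{Tr}_\Lambda B.\tag{6}$$

For positive A and B, we write Tr(AB) for Tr(A^{1/2}BA^{1/2}), and similarly for Tr_Λ.

**Lemma 6.** Cut S along one curve, or along two curves as in (d). For each component choose either its pure mapping class group or the trivial group, and let Λ₀ be their product. Let Λ⊂Γ be the extension of Λ₀ by the twists about the cutting curves.

Then Λ is square-integrable if and only if Λ₀ is square-integrable on almost every fibre. In that case, for decomposable Λ-invariant A≥0,

$$\operatorname{Tr}_\Lambda A=\int\operatorname{Tr}_{\Lambda_0}A(\ell)\,\prod_i d\mu(\ell_i),\qquad d\mu(\ell)=\frac{\ell\,d\ell}{8\pi^2\hbar}.$$

*Proof.* In the variables sᵢ=ℓᵢ²/8π²ħ, the twists act by e^{−2πisᵢ}. Divide the space of parameters into unit cubes. Each cube gives a Λ-invariant subspace.

Given a measurable field X(s) of partitions of unity on a cube, take X^{1/2}ΠX^{1/2}, where Π projects onto functions constant in s. By Fourier series, its translates under the twists sum to X(s). This gives a partition of unity for Λ and the trace formula.

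Conversely, compress a partition of unity for Λ to a cube and sum it over the twists. The result commutes with each e^{2πisᵢ}, so it is decomposable. Its fibres are partitions of unity for Λ₀. ∎

**Proposition 7.** The representation π is square-integrable for n≥2 and all L, and for n=1 and almost all L.

*Proof.* For n≥2 we induct on χ. The thrice-punctured sphere is trivial. Otherwise choose a gap G whose pants has connected complement with at least two punctures. Its stabilizer Λ has a partition of unity X, by induction and Lemma 6.

The operator B=m(G) is injective. By Proposition 5, Σ=Σ_{Γ/Λ}γ·B is bounded, and it is injective and Γ-invariant. So B^{1/2}Σ^{−1/2} extends to a contraction C. Then C\*XC is a partition of unity for Γ.

For n=1, cut the twice-punctured surface of genus g along a curve enclosing both punctures, and use the converse in Lemma 6. ∎

## 7. A trace estimate

We prove Theorems A and B together, by induction on χ. Assume the dimension formula for surfaces with at least two punctures and complexity below χ, and for once-punctured surfaces of complexity below χ−1. The base case is V_{0,3}=1.

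Let β′ be puncture 2, and let m′ be its measure from Proposition 4.

Two disjoint non-isotopic arcs ρ₁, ρ₂ from β to β′ fill a four-holed sphere Y with boundary β, β′, δ, δ′. Each of δ and δ′ is a curve or a puncture. A *frame* σ is such an ordered pair of arcs, together with a choice of which boundary component is called δ. There are finitely many Γ-orbits of frames.

Let k be the loop at β parallel to δ, and let k′ be the loop at β′ parallel to δ′. They bound an annulus triangulated by ρ₁ and ρ₂. Flipping ρ₁ gives an arc ρ₃, flipping ρ₂ next gives ρ₄, and so on. At β these arcs start in the corner between ρ₂ and k. They converge monotonically to the endpoint of the gap containing that end of k.

Define two open intervals.

- I_σ, at β, lies between ρ₂ and ρ₃ in this corner.
- J_σ, at β′, contains ρ₁. It extends on either side to the nearest end of a loop at β′ parallel to δ or δ′.

For an arc e from β′ to β, write G_e for its gap at β′. Let Γ_σ be the stabilizer of σ.

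**Proposition 8.** Tr_{Γ_σ}( m(I_σ) Σ_{e∈J_σ} m′(G_e) ) is finite.

*Proof.* Triangulate so that β′ has valence two and both loops are based at β. Flipping these loops gives arcs a and a′ from β′, which cross δ and δ′ or end at them. The interval from a through ρ₁ to a′ contains J_σ.

This remains true after twisting a about δ and a′ about δ′. Hence the sum is at most B₁+B₂, where B₁ and B₂ are limits under twisting of the masses on the two sides of ρ₁. We choose the twist directions below. At a puncture we do not twist.

By (a) and (c), the operators A=m(I_σ), B₁ and B₂ act on the factor H_Y(L₁,L₂,ℓ,ℓ′) of the cut system. The other factors have polynomial dimension, by induction. By Lemma 6 it suffices to prove

$$\operatorname{Tr}_{H_Y}(AB_i)=O\big((1+\ell+\ell')^{-\infty}\big).\tag{7}$$

*Coordinates.* Up to a reflection, the two triangles of the annulus are (ρ₁,ρ₂,k) and (ρ₁,ρ₂,k′). Put x_{ρ₁}=y and x_{ρ₂}=2u−y. Up to constants depending only on L, the Casimir relations give

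x_k=−u−ℓ/2 and x_{k′}=−u−ℓ′/2.

Let ψ_{y,u} be the translate of a fixed Gaussian centred at (y,u).

*Concentration.* The *tropical value* z^t of a coordinate z is obtained from the centre by using (1) with x₊ in place of φ. In every fixed triangulation, each monomial in the operators x_e−x_e^t is bounded on ψ_{y,u}, uniformly in y, u, ℓ, ℓ′.

This is clear in the initial triangulation. It survives a flip, because |φ(x)−s₊|≤|x−s|+φ(0) and the derivatives of φ are bounded. It also survives adding a constant to a coordinate and to its tropical value. Since F_L≤1 and F_L decays exponentially at −∞, we get for every N

$$\langle F_L(z)\rangle_{\psi_{y,u}}\le C_N\big(1+(-z^t)_+\big)^{-N}.\tag{8}$$

*Tropical values.* We compute up to bounded errors. Consider a punctured digon whose loop has coordinate w−ℓ/2. Two flips, with coordinates w∓ℓ/2, move the loop to the other vertex. They add w−max(|w|,ℓ/2) to the side following the loop, and they replace w by −w.

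For A, flip ρ₁. Then x_{ρ₂}=2u−|y| and w=y₊−u, and ρ₂ follows k. Move k to β′, so that β has valence two. By (5), A=F_{L₁}(z), where

$$z^t=u+\min(y,0)-\max(|u-y_+|,\ell/2).$$

For the Bᵢ, start again and move k′ to β. Then x_{ρ₁}=r and x_{ρ₂}=−r, where

r=y−u−max(|u|,ℓ′/2).

Flip one of the loops and then ρ₂, so that β′ has valence two again. By (c), we can choose the twist directions so that the two loop coordinates tend to −u−ℓ/2 and u+ℓ′/2. Then Bᵢ=F_{L₂}(zᵢ), where

$$z_1^t=\min(r,\ r+w_1,\ w_1),\qquad w_1=-u-\ell/2,$$

$$z_2^t=\min(-r,\ -r+w_2,\ w_2),\qquad w_2=-u-\ell'/2.$$

*Conclusion.* Let R≥1. If z^t≥−R, then u≥ℓ/2−R and −R≤y≤2u+R. If also zᵢ^t≥−R, then u≤R, so |u|, |y| and ℓ are O(R). So is ℓ′: use r≥−R when i=1, and w₂≥−R when i=2. Thus, for some ε>0,

max(−z^t,−zᵢ^t)≥ε(|y|+|u|+ℓ+ℓ′)−C.

The coherent states resolve the identity, so

$$\|A^{1/2}B_i^{1/2}\|_{HS}\le C\iint\|A^{1/2}\psi_{y,u}\|\,\|B_i^{1/2}\psi_{y,u}\|\,dy\,du .$$

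Now (8) gives (7). ∎

## 8. The gaps have full mass

**Lemma 9.** If θ∈O lies in no gap, there is an arc e from β′ to β such that infinitely many frames σ satisfy both θ∈I_σ and e∈J_σ.

*Proof.* *Choice of e.* Let Ω be the compact lamination on which θ accumulates. Let D be the component of S∖(θ∪Ω) containing the cusp β′.

Some boundary leaf l of D lies in Ω. Otherwise, since D has finite area, the forward end of a lift of θ would be asymptotic to another lift of θ. Then θ would end in a cusp or spiral onto a closed geodesic.

Join β′ to l by a simple path in D, and extend it a short way across l. The ray θ meets the extension. From its first meeting, follow θ back to β. This gives a simple arc e. Lifts of D are convex, so the geodesic representative of e stays in D until it crosses l.

Consequently the crossings of θ with e accumulate at that point of l, and none lies closer to β′. So θ has infinitely many *record* crossings, each closer to β′ along e than all earlier ones.

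*The frames.* Following θ to a record and then e back to β′ gives a simple arc. These are unicorn arcs, and consecutive ones are disjoint up to isotopy [HPW]. Fix a lift θ̃, starting at ∞. The lifts of e through the records shrink to the endpoint of θ̃, so the unicorn arcs converge to θ in O. In particular, infinitely many consecutive pairs ρ₁, ρ₂ are non-isotopic.

Fix such a pair. Let ẽ₁, ẽ₂ be the lifts of e through the two records, starting at cusps p₁, p₂. Starting from p₂, the geodesic ẽ₂ crosses θ̃. Later it crosses another lift of θ, at a point above the first record. Let q be the initial cusp of that lift.

The geodesic [p₂,q] is a lift of ρ₁, so q≠∞. Lifts of θ are disjoint, so θ̃ separates p₂ from q. Thus θ̃ crosses a lift of ρ₁ issuing from p₂. It therefore crosses the one adjacent to [∞,p₂] on that side. This says that θ starts in a corner between ρ₂ and a loop at β parallel to a boundary component of Y. Call that component δ.

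In the same way, ẽ₁ separates ∞ from p₂, so it crosses the lift [∞,p₂] of ρ₂. This says that e∈J_σ for σ=(ρ₁,ρ₂,δ).

Let ρ₃, ρ₄, … be the arcs of §7 for this frame. Since θ lies in no gap, it lies between ρ_j and ρ_{j+1} for some j≥2. So θ∈I_{σ′} for σ′=(ρ_{j−1},ρ_j,δ).

Also J_{σ′}⊃J_σ. Indeed, both intervals start at the same end of k′. The interval J_σ stops before ρ₂, while J_{σ′} passes ρ₂ if j>2.

Finally, ρ_j lies between the unicorn arc ρ₂ and θ. Since the unicorn arcs converge to θ, we obtain infinitely many distinct frames. ∎

**Proof of Theorem A.** Fix an arc e from β′ to β. Let X_e be a partition of unity for its stabilizer Γ_e. Put Z=m′(G_e)^{1/2}X_e m′(G_e)^{1/2}, so that Σ_{γ∈Γ_e}γ·Z=m′(G_e).

Transport each frame to a fixed representative of its orbit. By (6) and Proposition 8,

$$\sum_{\sigma:\,e\in J_\sigma}\operatorname{Tr}\big(m(I_\sigma)Z\big)=\sum_{\sigma\bmod\Gamma}\operatorname{Tr}_{\Gamma_\sigma}\Big(m(I_\sigma)\sum_{\gamma:\,\gamma e\in J_\sigma}\gamma\cdot Z\Big)<\infty .$$

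Hence Σ_{σ: e∈J_σ}⟨m(I_σ)⟩_ψ is finite for ψ in the span of the ranges of the operators γ·Z^{1/2}, γ∈Γ_e. This span is dense, because m′(G_e) is injective.

Now fix a unit vector ψ and ε>0, and enumerate the arcs from β′ to β as e₁,e₂,…. Every finite union of intervals has mass at most 1. So, by approximating ψ, we can discard finitely many of the frames with eᵢ∈J_σ in such a way that every finite union of the remaining I_σ has expected mass below ε2⁻ⁱ.

By Lemma 9, the remaining intervals, taken over all i, cover the complement of the gaps. Enlarge the gaps to open intervals, at a total cost below ε in expected mass. The circle O is compact, so finitely many of all these intervals cover it. Therefore

$$1\le\sum_G\langle m(G)\rangle_\psi+2\varepsilon .$$

Together with Proposition 5, this proves the identity. ∎

## 9. The dimension

We use the deformed Mirzakhani recursion [CEMR, (2.13)–(2.14)]. The polynomials V_{g,n} are symmetric, V_{0,3}=1, and for χ≥2

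$$\begin{aligned}V_{g,n}(L)={}&\iint K(L_1,x+y)\Big[V_{g-1,n+1}(x,y,L_2,\dots,L_n)+\sum V_{g_1}(x,L_I)\,V_{g_2}(y,L_J)\Big]d\mu(x)\,d\mu(y)\\&+\sum_{j\ge2}\int\big[K(L_1,x+L_j)+K(L_1,x-L_j)\big]\,V_{g,n-1}\big(x,(L_i)_{i\ne1,j}\big)\,d\mu(x).\end{aligned}\tag{9}$$

The unlabelled sum is over ordered stable splittings g₁+g₂=g and I⊔J={2,…,n}. To compare notation, put x=4πbP. Then dμ=2P dP, and the Fourier transform of φ″ gives their kernel:

$$P_1K(L_1,x)=\frac{P_1}2-\int_0^\infty\frac{\sin(4\pi tP)\sin(4\pi tP_1)}{\sinh(2\pi bt)\sinh(2\pi t/b)}\,dt .$$

**Proof of Theorem B.** Write d_{g,n}(L)=dim_Γ H_S(L). Apply Tr_Γ to Theorem A, using (6) and Lemma 6. This gives (9) with d in place of V.

By induction, every term on the right is known, except d_{g,1} when n=2. We determine it by comparing the identities at the two punctures.

Take boundary lengths (0,L), and put

$$h(s,x)=\varphi'\Big(\frac{s-x}2\Big)+\varphi'\Big(\frac{-s-x}2\Big).$$

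A curve α enclosing both punctures contributes h(L,ℓ_α) to the identity at the first puncture. At the second it contributes 2K(L,ℓ_α)=L⁻¹∫₀^L h(s,ℓ_α)ds. The difference is k(L,ℓ_α), where

$$k(L,x)=\frac1L\int_0^Ls\,\partial_sh(s,x)\,ds,\qquad \partial_sh=\frac12\Big[\varphi''\Big(\frac{s-x}2\Big)-\varphi''\Big(\frac{s+x}2\Big)\Big]\ge0 .$$

Let D₁ and D₂ be the first sums in the two identities. Subtracting the identities gives

Σ_α k(L,ℓ_α)+D₁=D₂.

The traces of D₁ and D₂ are finite and known by induction. Comparing with (9) and using the symmetry of V_{g,2}, we obtain

$$\int k(L,x)\,d_{g,1}(x)\,d\mu(x)=\int k(L,x)\,V_{g,1}(x)\,d\mu(x)\qquad(L>0).$$

By Tonelli's theorem, the same equality holds with ∂_s h(s,x) in place of k(L,x), for almost every s>0.

The right side is then polynomially bounded in s. The kernel ∂_s h is nonnegative, and for large s it is bounded below on |x−s|≤1. Hence the odd extension of x(d_{g,1}−V_{g,1})(x) is a tempered distribution, taken as a principal value at 0. Its convolution with φ″(·/2) vanishes. The Fourier transform of φ″ has no real zeros, so d_{g,1}=V_{g,1} almost everywhere.

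Now (9) gives d_{g,n}(L)=V_{g,n}(L) for every L. This completes the induction. ∎

## References

- [AS] M. Atiyah, W. Schmid, *A geometric construction of the discrete series for semisimple Lie groups*, Invent. Math. 42 (1977).
- [BGKRX] G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, Y. Xie, *Virasoro conformal blocks and modular functor from Liouville CFT*, arXiv:2610.03540.
- [CF] L. Chekhov, V. Fock, *A quantum Teichmüller space*, Theor. Math. Phys. 120 (1999).
- [CEMR] S. Collier, L. Eberhardt, B. Mühlmann, V. Rodriguez, *The Virasoro minimal string*, SciPost Phys. 16 (2024), arXiv:2309.10846.
- [E] L. Eberhardt, *Off-shell partition functions in 3d gravity*, arXiv:2204.09789.
- [FG] V. Fock, A. Goncharov, *The quantum dilogarithm and representations of quantum cluster varieties*, Invent. Math. 175 (2009).
- [FT] L. Faddeev, L. Takhtajan, *The spectral theory of a functional-difference operator in conformal field theory*, Izv. Math. 79 (2015).
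- [H] A. Hatcher, *On triangulations of surfaces*, Topology Appl. 40 (1991).
- [HPW] S. Hensel, P. Przytycki, R. Webb, *1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs*, J. Eur. Math. Soc. 17 (2015).
- [HS] Y. Huang, Z. Sun, *McShane identities for higher Teichmüller theory and the Goncharov–Shen potential*, arXiv:1901.02032.
- [Ip] I. Ip, *Representation of the quantum plane, its quantum double and harmonic analysis on GL_q⁺(2,ℝ)*, Selecta Math. 19 (2013).
- [K1] R. Kashaev, *Quantization of Teichmüller spaces and the quantum dilogarithm*, Lett. Math. Phys. 43 (1998).
- [K2] R. Kashaev, *The quantum dilogarithm and Dehn twists in quantum Teichmüller theory*, in Integrable Structures of Exactly Solvable Two-Dimensional Models of Quantum Field Theory, Kluwer (2001).
- [Kim] H. K. Kim, *Irreducible self-adjoint representations of quantum Teichmüller space and the phase constants*, arXiv:2001.06802.
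- [Ma] A. Maloney, *Geometric microstates for the three dimensional black hole?*, arXiv:1508.04079.
- [Mc] G. McShane, *Simple geodesics and a series constant over Teichmüller space*, Invent. Math. 132 (1998).
- [Mi] M. Mirzakhani, *Simple geodesics and Weil–Petersson volumes of moduli spaces of bordered Riemann surfaces*, Invent. Math. 167 (2007).
- [SS] G. Schrader, A. Shapiro, *The algebraic modular functor conjecture in type Aₙ quantum Teichmüller theory*, arXiv:2509.03820.
- [T] J. Teschner, *An analog of a modular functor from quantized Teichmüller theory*, Handbook of Teichmüller Theory I (2007), arXiv:math/0510174.
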